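\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\newcommand{\La}{\Lambda}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\bA}{\mathbf A}
\newcommand{\fW}{\mathsf W}
\newcommand{\fS}{\mathsf S}
\newcommand{\fE}{\mathsf E}
\newcommand{\fN}{\mathsf N}

\begin{document}

\title[The Laplace--Varadhan lemma at finite Trotter number]{The non-commutative Laplace--Varadhan lemma at finite Trotter number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a quantum spin system with local Hamiltonian $H$ and mean-field term $G(\bar X,\bar Y)$, De Roeck, Maes, Neto\v cn\'y and Rey-Bellet considered the traces $\Tr(e^{-H/K}e^{|\La|G/K})^K$ and computed their growth rate for $K=\infty$. We compute it for every $K$ above a threshold proportional to the coupling strength, in any dimension and for noncommuting $X$ and $Y$. The order of the threshold is optimal: below it, the growth rate need not exist in dimension $d\ge2$. The same construction disproves the large deviation principle for quantum Gibbs states. It fails for a one-site observable in the unique KMS state of a finite-range interaction, and for some local observable in every faithful non-tracial translation invariant product state.
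\end{abstract}

\maketitle

\section{Introduction}

\subsection{Large deviations}
Suppose that probability measures $\mu_n$ on a compact interval obey a large deviation principle (LDP) with speed $v_n$ and rate function $I$. The Laplace--Varadhan lemma \cite{DZ} then says that, for continuous $g$,
\begin{equation}\label{LV}
\lim_n\frac1{v_n}\log\int e^{v_ng}\,d\mu_n=\sup_x\,(g(x)-I(x)).
\end{equation}
Empirical averages under a classical translation invariant Gibbs measure obey an LDP in every dimension and at every temperature. In a quantum state $\omega$, the empirical average $\bar X_\La$ of a local observable also has a distribution, given by the spectral theorem. For quantum Gibbs states the LDP is known in several regimes, but the general case has been an open problem, see \cite{OR}.

\subsection{Mean-field interactions}
For a classical Gibbs measure with Hamiltonian $H_\La$, the integral in \eqref{LV} is, up to normalization, the partition function of $H_\La-|\La|g(\bar X_\La)$. Large deviations and mean-field free energies are therefore the same subject. In quantum systems they separate, because $H_\La$ and $\bar X_\La$ do not commute.

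\subsection{Noncommutative extensions}
De Roeck, Maes, Neto\v cn\'y and Rey-Bellet \cite{DMNR} placed both problems in one family,
\begin{equation}\label{family}
\frac1{|\La|}\log\Tr\big(e^{-H_\La/K}\,e^{|\La|G/K}\big)^K,\qquad 0<K\le\infty.
\end{equation}
We call $K$ the Trotter number. The value $K=1$ corresponds to large deviations, and $K=\infty$ to the free energy of $H_\La-|\La|G$. The main theorem of \cite{DMNR} is a formula like \eqref{LV} for $K=\infty$. Finite $K$ is not treated there, nor is the exchange of the limits in $K$ and $\La$.

We find the limit of \eqref{family} for all $K\ge K_0$, where $K_0$ is proportional to the size of the couplings. The system may be at any temperature, and phase coexistence is allowed. We then show that for $d\ge2$ a restriction of this order is necessary, and that the quantum LDP is false in general.

\subsection{Several non-commuting observables}
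For $K=\infty$, two averages $\bar X_\La,\bar Y_\La$ behave as if they had a joint rate function on $\R^2$ \cite{DMNR}. At finite $K$ no such function exists, even for independent spins. The operator $e^{|\La|G/K}$ generates an imaginary-time motion of the averages, which takes them into the complex plane. Our variational formula accordingly runs over paths in $\C^2$. For a single observable there is no such motion, and the form \eqref{LV} survives.

\subsection{Comparison with previous results}
The case $K=\infty$ was solved for one-site interactions in \cite{PRV,RW}, for chains in \cite{HMOP}, and in general in \cite{DMNR}. Bru and de Siqueira Pedra \cite{BP} developed a theory for fermions, which includes minimax formulas in the tradition of Bogoliubov's approximating Hamiltonians. Theorem \ref{main} is a finite-$K$ counterpart of such formulas. We know of no earlier result for nonlinear functions of noncommuting averages at finite $K$ in this setting. The bound of order $K^{-2}$ in that theorem is of a type familiar for short-range Hamiltonians, see e.g.\ \cite{CSTWZ}.

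For $K=1$, the LDP holds for one-site observables at high temperature, with partial results for other observables \cite{NR,LR}. It also holds for chains \cite{O}, and in certain commuting or asymptotically decoupled situations \cite{OR}. Theorem \ref{one} carries results of this type over to other values of $K$. Its proof uses overlaps of spectral projections, as \cite{OR} does.

Our counterexamples use Bouch's discovery \cite{B} that some planar trees with $n$ sites can be grown in $n!/C^n$ ways. The closest earlier works are those of Pettinari \cite{P} and Wesle \cite{W}, who used this idea to disprove weak Gibbsianity. They show that a KMS state and a finite-volume Gibbs state can give exponentially different probabilities to one event. That still allows each of the two to obey an LDP of its own. To rule out an LDP we add a kinetic constraint, under which the growth can start only after a whole square has been checked against local tiling rules. Forcing shapes by such rules is a standard device \cite{GR}.

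\subsection{Outline}
Section \ref{setup} fixes the notation and Section \ref{results} states the results. Theorem \ref{main} is proved in Sections \ref{approx}--\ref{prooflin}, and Theorem \ref{one} in Section \ref{secone}. The counterexamples are in Section \ref{counter}, with one counting argument left to Appendix \ref{app}.

\section{Setup}\label{setup}

\subsection{Hamiltonian and observables}
Each site of $\Z^d$ carries a copy of a finite-dimensional Hilbert space. We write $\cB_\La$ for the operators on a finite set $\La$, $N=|\La|$ for its volume, and $\tau_j$ for the translations. The interaction $\Phi=(\Phi_S)$ is Hermitian, translation invariant and of finite range, and
\[
H_\La=\sum_{S\subset\La}\Phi_S,\qquad r(\Phi)=\sum_{S\ni0}\|\Phi_S\|.
\]
For a Hermitian local observable $X$, let $X_\La$ be the sum of the translates of $X$ supported in $\La$, and let $\bar X_\La=X_\La/N$. Limits $\La\nearrow\Z^d$ are in the sense of Van Hove, and $\La_L$ is a cube of side $L$.

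\subsection{Noncommutative polynomials}
Let $G$ be a self-adjoint polynomial in two noncommuting Hermitian variables, and let $r(G)$ be the sum of the moduli of its coefficients. Letting the variables commute gives a polynomial $g$ on $\C^2$. We study
\[
P^K_\La(G)=\frac1N\log\Tr\Big(e^{-H_\La/2K}\,e^{NG(\bar X_\La,\bar Y_\La)/K}\,e^{-H_\La/2K}\Big)^K
\]
and $P^\infty_\La(G)=N^{-1}\log\Tr e^{-H_\La+NG(\bar X_\La,\bar Y_\La)}$. Theorem 3.1 of \cite{DMNR} states that
\begin{equation}\label{old}
\lim_{\La\nearrow\Z^d}P^\infty_\La(G)=\sup_{x\in\R^2}\inf_{u\in\R^2}\big(p_\infty(u)+g(x)-u\cdot x\big),
\end{equation}
where $p_\infty(u)$ is the same limit for the linear polynomial $u\cdot x$.

\subsection{Paths}
Let $\cP_r$ be the set of continuous paths $[0,1]\to\C^2$ whose two components have modulus at most $r$. The product $u\cdot x=u_1x_1+u_2x_2$ is bilinear and $|u|$ is the Euclidean norm. Integrals without limits are over $t\in[0,1]$. Given a path $u$, solve
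\[
\dot U_t=\tfrac1{2K}\,U_t\,\big(u_1(t)X_\La+u_2(t)Y_\La\big),\qquad U_0=1,
\]
and define the linearized pressure
\begin{equation}\label{pK}
p_K[u]=\lim_{\La\nearrow\Z^d}\frac1N\log\Tr\big(U_1e^{-H_\La/K}U_1^*\big)^K.
\end{equation}
It involves only short-range operators and does not depend on $G$.

\section{Results}\label{results}

Throughout, $0<K<\infty$ unless stated otherwise.

\begin{theorem}\label{main}
There are constants $R,c,C$, depending only on $d$, $X$, $Y$, the range of $\Phi$ and the degree of $G$, with the following property. Let $K\ge K_0:=C(r(\Phi)+r(G))$. Then the limit \eqref{pK} exists for $u\in\cP_{K/4R}$, and
\begin{multline}\label{formula}
\lim_{\La\nearrow\Z^d}P^K_\La(G)\\
=\sup_{x\in\cP_R}\ \inf_{u\in\cP_{K/4R}}\Big\{p_K[u]+\int\Big(\re\big(g(x)-u\cdot x\big)+\frac c{2K}|u-\nabla g(x)|^2\Big)\Big\}.
\end{multline}
In particular, the limit depends on $G$ only through $g$. Moreover, for every finite $\La$,
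\begin{equation}\label{trotter}
|P^K_\La(G)-P^\infty_\La(G)|\le K_0^3/K^2.
\end{equation}
\end{theorem}

By \eqref{trotter}, the limits in $K$ and $\La$ commute, and \eqref{old} holds along any $K_\La\to\infty$, however slow. Formula \eqref{old} is also what \eqref{formula} reads at $K=\infty$. There the quadratic term and the bound on $u$ disappear and $p_\infty[u]=p_\infty(\int\re u)$, so the infimum is $-\infty$ unless $x$ is a real constant.

\begin{theorem}[One observable]\label{one}
Let $G=g(\bar X_\La)$, where $g$ is real and $\lambda$-Lipschitz on $[-\|X\|,\|X\|]$. Assume that $d=1$, or that $K\ge C(r(\Phi)+\lambda)$. Then $p_K(u)=\lim_\La P^K_\La(u\bar X_\La)$ exists for $u\in[-\lambda,\lambda]$, and
\[
\lim_{\La\nearrow\Z^d}P^K_\La(G)=\sup_{|x|\le\|X\|}\big(g(x)-I_K(x)\big),\qquad I_K(x)=\sup_{|u|\le\lambda}\big(ux-p_K(u)\big).
\]
\end{theorem}

In higher dimensions the condition on $K$ cannot be dropped, even for linear $G$.

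\begin{theorem}[Below the threshold]\label{fail}
Let $d\ge2$.
\begin{enumerate}
\item There are a spin system with interaction $\Phi$, a one-site observable $X$ and a constant $C'$ such that, for the interaction $\beta\Phi$, the sequence $P^K_{\La_L}(\beta\bar X_{\La_L})$ has no limit whenever $\beta\ge C'(K+1)$.
\item Let $\Phi$ be any one-site interaction for which $\Phi_{\{0\}}$ is not a multiple of the identity. For every $K$ there is a local observable $X$ such that $P^K_{\La_L}(\bar X_{\La_L})$ has no limit.
\end{enumerate}
\end{theorem}

Part (1) shows that $K_0$ must grow linearly with the couplings. Both parts exploit the way in which $H_\La$ or $X_\La$ is cut off at the boundary. The next result involves no such choice.

\begin{theorem}[Failure of the large deviation principle]\label{kms}
Let $d\ge2$. There are a translation invariant finite-range interaction and a one-site observable $X$ such that, for all large $\beta$, there is exactly one $\beta$-KMS state $\omega$, and
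\[
\limsup_{L\to\infty}L^{-d}\log\omega\big(e^{\beta X_{\La_L}}\big)-\liminf_{L\to\infty}L^{-d}\log\omega\big(e^{\beta X_{\La_L}}\big)\ge\beta/5.
\]
By \eqref{LV}, the distributions of $\bar X_{\La_L}$ in $\omega$ obey no LDP with speed $L^d$.
\end{theorem}

\textbf{Product states.} Take $K=1$ in Theorem \ref{fail}(2), and recall that the LDP holds in the tracial state \cite{OR}. It follows that, for $d\ge2$, a faithful translation invariant product state obeys the LDP for all local observables if and only if it is tracial. The LDP thus fails for independent qubits in an arbitrarily weak field.

\smallskip
\textbf{No joint rate function.} Let $H_\La=-\sum_j\sigma^z_j$, $X=\sigma^x_0$ and $Y=\sigma^y_0$. For constant real $u$,
\[
p_K[u]=\log(2\cosh K\theta),\qquad \cosh\theta=\cosh(1/K)\cosh(|u|/K).
\]
For $u\ne0$ this strictly exceeds $p_\infty(u)=\log(2\cosh\sqrt{1+|u|^2})$. The difference is of exact order $K^{-2}$, so the power in \eqref{trotter} is optimal.

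Now $G=\bar X_\La^2+\bar Y_\La^2$ commutes with $H_\La$, and $|x|^2=\sup_u(u\cdot x-|u|^2/4)$. By \eqref{old}, $P_\La^K(G)$ therefore tends to $\sup_u(p_\infty(u)-|u|^2/4)$ for every $K$. This supremum is attained at some $u\ne0$, because $\tanh1>1/2$. A formula $\sup_{\R^2}(g-I_K)$ valid for this $G$ and all linear ones would give the strictly larger value $\sup_u(p_K[u]-|u|^2/4)$. So no such formula exists.

\smallskip
\textbf{What is not covered.} We do not decide the case of two observables with $d=1$ and $K<K_0$. The counterexamples are built for the purpose, and say nothing about standard models such as the Heisenberg model.

\section{Approximation by blocks and by linear interactions}\label{approx}

\subsection{Imaginary-time locality}
For $A\in\cB_\La$ and $\kappa\ge0$, put
\begin{align*}
|A|_\kappa&=\inf\sum_Se^{\kappa|S|}\|A_S\|,\\
\|A\|_\kappa&=\inf\Big(\sum_Se^{\kappa|S|}\|A_S\|+N\max_j\sum_{S\ni j}e^{\kappa|S|}\|A_S\|\Big).
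\end{align*}
The infima run over decompositions $A=\sum_{S\subset\La}A_S$ with $A_S\in\cB_S$, where $S=\emptyset$ is allowed. Both norms are submultiplicative and invariant under adjoints, and $\|A\|\le|A|_\kappa\le\|A\|_\kappa$. We write $\{A,B\}=N[A,B]$. The following estimates are of a standard kind, cf.\ \cite[Section 6.2.1]{BR}.

\begin{lemma}\label{loc}
Let $\kappa\ge1$.
\begin{enumerate}
\item $\|\{A_n,\dots\{A_1,B\}\dots\}\|_{\kappa-1}\le4^nn!\,\|B\|_\kappa\prod_i\|A_i\|_\kappa$.
\item Let $\dot U_t=NU_tA(t)$ and $U_0=1$, with $\|A(t)\|_\kappa\le1/8$ on $[0,1]$. Then
\[
\|U_tBU_t^{-1}\|_{\kappa-1}\le2\|B\|_\kappa,\qquad\|U_tBU_t^{-1}\|\le2|B|_1.
\]
\item If, in addition, $U'_t$ is generated in the same way by any $A'(t)$, then
\[
\|(U'_1U_1^{-1})^{\pm1}\|\le\exp\Big(2N\int|A'-A|_1\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Only pairs $A_S,B_T$ with $S\cap T\ne\emptyset$ contribute to a commutator. For an optimal decomposition, $N\sum_{S:S\cap T\ne\emptyset}e^{\kappa|S|}\|A_S\|\le|T|\,\|A\|_\kappa$. Also $|T|e^{-\delta|T|}\le1/(e\delta)$. Hence
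\[
|\{A,B\}|_{\kappa-\delta}\le\tfrac2{e\delta}\|A\|_\kappa|B|_\kappa,\qquad
\|\{A,B\}\|_{\kappa-\delta}\le\tfrac4{e\delta}\|A\|_\kappa\|B\|_\kappa,
\]
where for the second bound one treats $j\in S$ and $j\in T$ separately. Use these $n$ times with $\delta=1/n$. Since $(n/e)^n\le n!$, we get (1), and also its version with $|\cdot|$ on the left side and on $B$. The $n$-th term of the Dyson series of $U_tBU_t^{-1}$ is then at most $2^{-n}$ times the relevant norm of $B$, which gives (2). Finally, $T_t=U'_tU_t^{-1}$ solves $\dot T_t=NT_t\,U_t(A'-A)U_t^{-1}$, which gives (3).
\end{proof}

\begin{proof}[Proof of \eqref{trotter}]
Let $A=-H_\La/NK$ and $B=G(\bar X_\La,\bar Y_\La)/K$. If $C$ is large, then $J:=\|A\|_2+\|B\|_2\le K_0/8K\le1/8$. The product $U_t'=e^{tNA/2}e^{tNB}e^{tNA/2}$ is generated by
\[
A'(t)=\tfrac12A+e^{-tNA/2}\big(B+\tfrac12e^{-tNB}Ae^{tNB}\big)e^{tNA/2}.
\]
In the expansion in $t$, the constant term is $A+B$ and the linear term vanishes. By Lemma \ref{loc}(1), the term of order $n$ has $|\cdot|_1$-norm at most $(4J)^nJ$. So $|A'(t)-A-B|_1\le32J^3$. By Lemma \ref{loc}(3), the ordered singular values of the positive operators $U_1'$ and $e^{N(A+B)}$ agree up to factors $e^{\pm64NJ^3}$. Thus $|P^K_\La-P^\infty_\La|\le64KJ^3\le K_0^3/K^2$.
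\end{proof}

\subsection{The trace functional}
For $M\in\cB_\La$, let
\[
\cF(M)=\frac1{2KN}\log\Tr(MM^*)^K,
\]
and let $\rho_M$ be the state with density proportional to $(MM^*)^K$. Comparing singular values gives
\begin{equation}\label{ideal}
\cF(TMT')\le\cF(M)+N^{-1}\log\big(\|T\|\|T'\|\big).
\end{equation}

\begin{lemma}\label{proj}
For every orthogonal projection $E$,
\[
\cF(EM)\ge\cF(M)+\max(1,\tfrac1{2K})\,N^{-1}\log\rho_M(E).
\]
\end{lemma}

\begin{proof}
Put $T=MM^*$. If $2K\ge1$, H\"older's inequality for the product $ET^{1/2}\cdot T^{K-1/2}$ gives
\[
\Tr ET^K\le\big(\Tr(ETE)^K\big)^{1/2K}\big(\Tr T^K\big)^{1-1/2K}.
\]
If $2K<1$, Jensen's inequality in an eigenbasis of $ETE$ on the range of $E$ gives $\Tr ET^K\le\Tr(ETE)^K$.
\end{proof}

\subsection{Reduction to blocks}\label{blocks}
Choose $R\ge1$ such that, for all $\La$, the operators $\bar X_\La,\bar Y_\La$ and all their partial sums have $\|\cdot\|_6$-norm at most $R/2$. We rescale:
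\[
\epsilon=\frac1{8R},\quad F=\frac G{2K},\quad f=\frac g{2K},\quad w=\frac u{2K}\in\cP_\epsilon,\quad M=e^{-H_\La/2K}.
\]
By taking $C$ large, we may assume that $r(F)$ and $r(\Phi)/K$ are as small as needed. With $\bA=(\bar X_\La,\bar Y_\La)$ we have $\dot U_t=NU_t\,w(t)\cdot\bA$ and $\|w(t)\cdot\bA\|_6\le1/8$. Put
\[
\Pi_\La=\cF(e^{NF(\bA)}M),\qquad\pi_\La(w)=\cF(U_1M),\qquad\cS(x,w)=\int\re\big(f(x)-w\cdot x\big).
\]
With $\pi=\lim_\La\pi_\La$, the claim \eqref{formula} becomes
\begin{equation}\label{claim}
\lim_\La\Pi_\La=\sup_{x\in\cP_R}\inf_{w\in\cP_\epsilon}\Big\{\pi(w)+\cS(x,w)+c\int|w-\nabla f(x)|^2\Big\}.
\end{equation}

As in \cite{DMNR}, tile $\Z^d$ by translates of a cube $V$. A superscript $V$ means that in $H_\La,X_\La,Y_\La$ we keep only the terms lying in a single tile contained in $\La$. As $\La\nearrow\Z^d$, the discarded terms have $|\cdot|_1$-norm at most $N\,o_V(1)$, where $o_V(1)\to0$ as $V$ grows. Apply Lemma \ref{loc}(3) to $e^{NF}$, $U_1$ and $M^{-1}$, and use \eqref{ideal}. This gives
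\begin{equation}\label{dec}
\limsup_\La\Big(|\Pi_\La-\Pi^V_\La|+\sup_w|\pi_\La(w)-\pi^V_\La(w)|\Big)=o_V(1).
\end{equation}
The trace in $\pi^V_\La(w)$ factorizes over the tiles, so $\pi^V_\La(w)\to\pi_V(w)$. Hence $\pi$ exists, and $\pi_V\to\pi$ uniformly on $\cP_\epsilon$.

\subsection{Linearization}
Let $\bA(t)=U_t\bA U_t^{-1}$. By Lemma \ref{loc}, the components of $\bA(t)$ and of $\dot\bA(t)=U_t\{w\cdot\bA,\bA\}U_t^{-1}$ have $\|\cdot\|_4$-norm at most $R$. Let $y$ be a $C^1$ path with $y,\dot y\in\cP_R$. Denote by $D_1(t),\dots,D_8(t)$ the Hermitian real and imaginary parts of the components of $\bA(t)-y(t)$ and $\dot\bA(t)-\dot y(t)$. Put
\[
Q=\sum_{k=1}^8\int D_k(t)^2,\qquad\eta=\frac1{256R^2},
\]
so that $\|\eta Q\|_4\le1/8$. The next lemma says that $e^{NF}$ and $U_1$ are interchangeable where $Q$ is small. It is proved in Section \ref{prooflin}.

\begin{lemma}[Linearization]\label{lin}
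There is $C_1$, depending only on $R$, such that, if $r(F)$ is small enough,
\[
\frac1N\log\big\|e^{-\eta NQ}\big(e^{NF(\bA)}U_1^{-1}\big)^{\pm1}\big\|\le\pm\cS(y,w)+C_1\int|w-\nabla f(y)|^2+\frac\eta{N^2}.
\]
The same holds with $\bA^V$ in place of $\bA$ throughout.
\end{lemma}

To remove the factor $e^{-\eta NQ}$, apply Lemma \ref{proj} and \eqref{ideal} with the spectral projection of $Q$ on $[0,\delta]$. For any invertible $T$,
\begin{equation}\label{weight}
\cF(e^{-\eta NQ}T)\ge\cF(T)-\eta\delta+\max(1,\tfrac1{2K})\,N^{-1}\log\rho_T(Q\le\delta).
\end{equation}

We also need the dependence of $\bA(t)$ on $w$. Subtract the Dyson series for $w$ and $w'$ term by term. By Lemma \ref{loc}(1), the $n$-th difference is $O(n2^{-n}\int|w-w'|)$. So, with $C_2$ depending only on $R$,
\begin{equation}\label{lip}
\sum_{i=1}^2\|A^w_i(t)-A^{w'}_i(t)\|\le C_2\int|w-w'|.
\end{equation}
We now fix $c=8C_1+2C_2+2R/\epsilon$. We take $r(F)$ so small that, on the polydisc of radius $R$,
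\begin{equation}\label{small}
|\nabla f|\le\epsilon/2,\qquad\|\nabla^2f\|\le1/(8c).
\end{equation}

\section{The lower bound}\label{lower}

Fix $x\in\cP_R$ and a cube $V$. For $w\in\cP_\epsilon$, let $y_w(t)=\rho_{U_1M}(\bA(t))$, computed in the volume $V$. Then $y_w,\dot y_w\in\cP_R$. The map
\[
w\mapsto\nabla f(x)+\frac1{2c}\,\overline{(x-y_w)}
\]
is continuous, sends $\cP_\epsilon$ into itself, and has equicontinuous image. By Schauder's theorem it has a fixed point $w$. Write $y=y_w$ and $v=w-\nabla f(x)$, so that $y-x=-2c\bar v$.

Consider the block system in $\La$. Its state $\rho_{U_1M}$ is a product of identical states on the tiles, and $\bA^V(t)$ is $|V|/N$ times a sum of identical one-tile observables. The same is true of its derivative. Hence $\rho_{U_1M}(Q)\to0$ as $\La\nearrow\Z^d$. We write
\[
e^{-\eta NQ}U_1M=\big(e^{-\eta NQ}U_1e^{-NF}\big)\,e^{NF}M
\]
and use \eqref{weight}, \eqref{ideal} and Lemma \ref{lin}. Letting $\delta\to0$ after $\La\nearrow\Z^d$, we get
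\[
\liminf_\La\Pi^V_\La\ge\pi_V(w)+\cS(y,w)-C_1\int|w-\nabla f(y)|^2.
\]
By Taylor's formula and \eqref{small},
\[
\cS(y,w)-\cS(x,w)\ge\int\Big(-\re\,v\cdot(y-x)-\frac{|y-x|^2}{8c}\Big)=\frac{3c}2\int|v|^2,
\]
and $|w-\nabla f(y)|\le2|v|$. Since $4C_1\le c/2$,
\[
\liminf_\La\Pi^V_\La\ge\pi_V(w)+\cS(x,w)+c\int|w-\nabla f(x)|^2.
\]
Bound the right side below by its infimum over $w$, and let $V$ grow, using \eqref{dec}. As $x$ was arbitrary, $\liminf_\La\Pi_\La$ is at least the right side of \eqref{claim}.

\section{The upper bound}\label{upper}

\subsection{Selection of a phase}
Take a Van Hove sequence along which $\Pi_\La$ converges, say to $\Pi$. Consider the $C^*$-algebra of bounded sequences $(B_\La)$, modulo those tending to zero in norm. Let $\mathfrak C$ be the subalgebra generated by the sequences with $\sup_\La\|B_\La\|_1<\infty$. It is commutative by Lemma \ref{loc}(1). Algebras of this kind are used in \cite{RW}.

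The limit of the states $\rho_{e^{NF}M}$ along a free ultrafilter is a state on $\mathfrak C$, hence a probability measure on its characters. Fix a character $\chi$ in the support of this measure.

For $w\in\cP_\epsilon$, we now put $y_w(t)=\chi(\bA^w(t))$. By Lemma \ref{loc}, the functions $t\mapsto\dot\bA^w(t)$ are equicontinuous as $\La$ varies. So $y_w$ is $C^1$, $\dot y_w=\chi(\dot\bA^w)$, and $y_w,\dot y_w\in\cP_R$. The operator $Q$ built from $w$ and $y_w$ belongs to $\mathfrak C$, and $\chi(Q)=0$.

For $\delta>0$, the element $(1-Q/\delta)_+$ is a nonnegative continuous function which equals $1$ at $\chi$. Its integral is therefore positive. Thus $\rho_{e^{NF}M}(Q\le\delta)$ stays away from zero along a subsequence. We write
\[
e^{-\eta NQ}e^{NF}M=\big(e^{-\eta NQ}e^{NF}U_1^{-1}\big)\,U_1M
\]
and use \eqref{weight}, \eqref{ideal} and Lemma \ref{lin}. Letting $\delta\to0$, we obtain
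\begin{equation}\label{up}
\Pi\le\pi(w)+\cS(y_w,w)+C_1\int|w-\nabla f(y_w)|^2\qquad\text{for all }w\in\cP_\epsilon.
\end{equation}

\subsection{The self-consistent path}
By \eqref{lip} and \eqref{small}, $w\mapsto\nabla f(y_w)$ is a contraction of $\cP_\epsilon$. Let $w_*$ be its fixed point and $x=y_{w_*}$, so that $\nabla f(x)=w_*$. For any $w$, put $a^2=\int|w-w_*|^2$. Then $|y_w-x|\le C_2a$ by \eqref{lip}, and hence
\[
\cS(y_w,w)\le\cS(x,w)+2C_2a^2,\qquad\int|w-\nabla f(y_w)|^2\le4a^2.
\]
Since $2C_2+4C_1\le c$, the bound \eqref{up} gives $\Pi\le\pi(w)+\cS(x,w)+ca^2$ for all $w$. This completes the proof of \eqref{claim} and of Theorem \ref{main}. \qed

\section{Proof of Lemma \ref{lin}}\label{prooflin}

For $|\theta|\le\eta$, write $B^\theta=e^{-\theta NQ}Be^{\theta NQ}$. By Lemma \ref{loc}(2), $\|B^\theta\|\le2|B|_1$. Fix a unit vector $\psi$ and put $m^2=\langle\psi,Q\psi\rangle+N^{-2}$. Constants $C_R$ depend only on $R$.

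\smallskip\noindent\textbf{Conjugation estimate.}
With $B=\{D_l(t'),D_k(t)\}$ we have
\[
\{D_l(t')^2,D_k(t)\}=2B\,D_l(t')+N^{-1}\{D_l(t'),B\}.
\]
Both $|B|_1$ and $|\{D_l(t'),B\}|_1$ are at most $C_R$. Put $\phi(\theta)^2=\sum_k\int\|D_k(t)^\theta\psi\|^2$. Since $\partial_\theta D_k^\theta=-\{Q,D_k\}^\theta$, we get
\[
\|\partial_\theta D_k(t)^\theta\psi\|\le C_R\big(\phi(\theta)+N^{-1}\big).
\]
As $\phi(0)^2=\langle\psi,Q\psi\rangle$, Gr\"onwall's inequality gives $\phi(\theta)\le C_Rm$.

Let $\xi(t)=\bA(t)-y(t)$. Any $C^1$ vector-valued function satisfies $\|\zeta(t)\|\le\int(\|\zeta\|+\|\dot\zeta\|)$. Also $(B^\theta)^*=(B^*)^{-\theta}$. Hence, for all $t$ and $i=1,2$,
\begin{equation}\label{xi}
\|\xi_i(t)^\theta\psi\|+\|(\xi_i(t)^\theta)^*\psi\|\le C_Rm.
\end{equation}

\smallskip\noindent\textbf{Taylor estimate.}
Put $\Theta(t)=F(\bA(t))-w(t)\cdot\bA(t)$ and $\alpha(t)=f(y(t))-w(t)\cdot y(t)$. Then
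\[
\Theta=\alpha+(\nabla f(y)-w)\cdot\xi+\mathcal R,
\]
where $\mathcal R$ is a combination of words of length at least two in $\xi_1,\xi_2$, with coefficients of total size $O(r(F))$. Apply \eqref{xi} to the first and last letter of each word, and bound the other letters in norm. For small $r(F)$ this gives $|\langle\psi,\mathcal R^\theta\psi\rangle|\le\eta m^2/2$. The linear term contributes at most
\[
C_Rm\,|w-\nabla f(y)|\le\eta m^2/2+C_1|w-\nabla f(y)|^2.
\]
Since $\psi$ was arbitrary, we have the operator inequalities
\begin{equation}\label{form}
\re\big(\pm\Theta(t)^\theta-\eta Q\big)\le\pm\re\alpha(t)+C_1|w(t)-\nabla f(y(t))|^2+\eta N^{-2}.
\end{equation}

\smallskip\noindent\textbf{Interpolation.}
The operator $T_t=U_te^{(1-t)NF(\bA)}$ solves $\dot T_t=-N\Theta(t)T_t$. Put
\[
W^-_t=e^{-t\eta NQ}T_tT_0^{-1},\qquad W^+_t=e^{-t\eta NQ}T_{1-t}T_1^{-1}.
\]
Then $W_0^\pm=1$, the operators $W_1^\pm$ are those in the lemma, and
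\[
\dot W^-_t=N\big(-\Theta(t)^{t\eta}-\eta Q\big)W^-_t,\qquad\dot W^+_t=N\big(\Theta(1-t)^{t\eta}-\eta Q\big)W^+_t.
\]
So \eqref{form} bounds the derivative of $N^{-1}\log\|W_t^\pm\psi\|$, and integration over $t$ proves the lemma. Only the norm bounds on $\bA$ were used, so the proof applies to $\bA^V$ as well. \qed

\section{Proof of Theorem \ref{one}}\label{secone}

\noindent\textbf{Reduction to blocks.}
Put $s=1/2K$. For $B=H_\La$ and $|t|\le s$, and for $B=X_\La$ and $|t|\le s\lambda$, we have, uniformly in $t$,
\begin{equation}\label{dec1}
\limsup_\La N^{-1}\log\|(e^{tB^V}e^{-tB})^{\pm1}\|=o_V(1).
\end{equation}
For $K\ge C(r(\Phi)+\lambda)$ this is Lemma \ref{loc}(3). For $d=1$ the same proof works, because $\|e^{tB}We^{-tB}\|$ is bounded uniformly in $\La$ and in the term $W$ of $B$ \cite{A}. To recall why, suppose that each term lies in an interval of $r$ sites. An $n$-fold commutator in which $k$ steps enlarge the supporting interval can be formed in at most $\binom nk(2r)^k(r(k+1))^{n-k}$ ways. After multiplication by $z^n/n!$, the sum over $n$ and $k$ is finite for every $z$.

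Let $E_i$ and $E'_i$ be the spectral projections of $X_\La$ and $X^V_\La$ on $[i,i+1)$, and let $\Gamma=\max_\pm\|e^{\pm s\lambda X_\La}e^{\mp s\lambda X^V_\La}\|$. Inserting these exponentials gives $\|E_iE'_j\|\le\Gamma e^{-s\lambda(|i-j|-1)}$. Since $g$ is $\lambda$-Lipschitz, summation over $i$ and $j$ yields
\[
\|e^{sNg(\bar X_\La)}e^{-sNg(\bar X^V_\La)}\|\le O(N^2)\,\Gamma.
\]
The same holds with $X_\La$ and $X^V_\La$ exchanged. By \eqref{dec1} and \eqref{ideal}, the estimate \eqref{dec} remains true for this $G$ and for constant $u\in[-\lambda,\lambda]$. In particular $p_K(u)$ exists, and $p_{K,V}(u):=P^K_V(u\bar X_V)$ converges to it uniformly.

\smallskip\noindent\textbf{Lower bound.}
Fix $x$ and $V$. Let $y(u)$ be the expectation of $\bar X_V$ in the state $\rho_{e^{suX_V}e^{-sH_V}}$. By continuity, either $y(u)=x$ for some $|u|\le\lambda$, or $y(\lambda)<x$, or $y(-\lambda)>x$. In each case we have found $u$ such that $y=y(u)$ satisfies $g(y)-uy\ge g(x)-ux$. In the corresponding block product state, $\bar X^V_\La$ concentrates at $y$. Lemma \ref{proj}, with the spectral projection on a small interval around $y$, and \eqref{ideal} give
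\[
\liminf_\La P^K_\La(G)\ge p_{K,V}(u)+g(y)-uy-o_V(1)\ge g(x)-I_K(x)-o_V(1).
\]

\smallskip\noindent\textbf{Upper bound.}
Divide $[-\|X\|,\|X\|]$ into finitely many intervals of length at most $\delta$. Along a subsequence realizing the limsup, the spectral projection of $\bar X_\La$ on one of them has expectation bounded below in $\rho_{e^{NF}M}$. Let $x$ lie in that interval. Lemma \ref{proj} and \eqref{ideal} give
\[
\limsup_\La P^K_\La(G)\le p_K(u)+g(x)-ux+2\lambda\delta\qquad\text{for all }|u|\le\lambda.
\]
Minimize over $u$, take the supremum over $x$, and let $\delta\to0$. \qed

\section{The counterexamples}\label{counter}

We work in $d=2$. For $d>2$, take independent copies of the model in parallel planes. All traces over cubes then factorize, and the proof of uniqueness below is unchanged.

\subsection{Labels}
Fix a prime $q$. A \emph{label} consists of a set of flags contained in $\{\fW,\fS,\fE,\fN\}$, a colour in $\{-,0,+\}$, a digit in $\Z/q\Z$, and at most one arrow, subject to these conditions:
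\begin{itemize}
\item with $\fW$ and $\fS$ (a \emph{root}): no arrow, colour $0$, digit $1$;
\item with $\fS$ but not $\fW$: arrow west, colour $+$, digit $1$;
\item with $\fW$ but not $\fS$: arrow south, colour $-$, digit $1$;
\item with neither $\fW$ nor $\fS$: arrow west or south;
\item with $\fE$ but not $\fS$: digit $0$;
\item with $\fE$ and $\fN$ (a \emph{tip}): colour $0$.
\end{itemize}
A site $x$ is either \emph{vacant} or \emph{occupied}. An occupied site carries a label and two \emph{registers} $a_x,b_x\in\{0,1,2\}$. These possibilities form an orthonormal basis of the one-site space, whose dimension we call $D$. If the arrow of $y$ points to an occupied site $x$, then $x$ is the \emph{parent} of $y$, and $y$ is a \emph{child} of $x$.

An occupied site $x$ is \emph{correct} if the following rules hold.
\begin{enumerate}
\item[i)] If $x$ has $\fE$, then $x+e_1$ is vacant. Otherwise $x+e_1$ is occupied, lacks $\fW$, and agrees with $x$ on $\fS$ and $\fN$.
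\item[ii)] If $x$ has $\fN$, then $x+e_2$ is vacant. Otherwise $x+e_2$ is occupied, lacks $\fS$, and agrees with $x$ on $\fW$ and $\fE$.
\item[iii)] If $x$ has neither $\fE$ nor $\fN$, then $x+e_1+e_2$ is occupied and has the colour of $x$. Its digit is the sum of the digits at $x+e_1$ and $x+e_2$.
\end{enumerate}
A \emph{plaque} is a finite set of correct sites which consists of a root and all its descendants. Distinct plaques are disjoint.

\begin{lemma}\label{shape}
With its root at the origin, a plaque is a square $\{0,\dots,\ell-1\}^2$, where $\ell$ is a power of $q$. The site $(i,j)$ has colour $\operatorname{sgn}(i-j)$, and $(\ell-1,\ell-1)$ is a tip. Conversely, such a square surrounded by vacancies can be labelled as a plaque, with any choice of west or south arrows at the sites with $i,j\ge1$.
\end{lemma}

\begin{proof}
Go east from the root. By i), we meet descendants with flag $\fS$ until the first flag $\fE$, say at $(\ell-1,0)$. Going north, we likewise meet the first $\fN$ at some $(0,\ell'-1)$.

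We claim that each site of the resulting rectangle is a descendant, and that its flags name exactly the sides on which it lies. This is clear on the axes. If it holds for $(i-1,j)$ and $(i,j-1)$, then these sites are correct, so i) and ii) show that $(i,j)$ is occupied and has the stated flags. Its arrow points to one of them, which proves the claim. The sites just east and north of the rectangle are vacant, so there are no other descendants.

By iii), the colour at $(i,j)$ is $\operatorname{sgn}(i-j)$ and the digit is $\binom{i+j}j$. The tip has colour $0$, so $\ell=\ell'$. The condition on the digits of the east side reads $(1-z)^{-\ell}\equiv1$ modulo $q$ and $z^\ell$. Write $\ell=q^km$ with $q\nmid m$. Then $(1-z)^{-\ell}\equiv(1-z^{q^k})^{-m}=1+mz^{q^k}+\cdots$, so the condition holds exactly when $m=1$. These flags, colours and digits also prove the converse.
\end{proof}

\subsection{Moves}
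The \emph{controllers} of $a_x$ are the registers $a_y$ of the children $y$ of $x$. The controller of $b_x$ is the $b$-register of the parent of $x$, or $a_x$ if $x$ is a root. A \emph{move} changes one register at a correct site:
\[
0\leftrightarrow1\ \text{ if all its controllers equal }0,\qquad1\leftrightarrow2\ \text{ if all its controllers equal }2.
\]
If the arrow of $x$ points to a vacancy, $b_x$ never moves. Moves change neither vacancies nor labels. In a finite sequence of moves, a register \emph{sweeps} if it takes both values $0$ and $2$.

\begin{lemma}\label{rigid}
If $b_x$ sweeps, then $x$ lies in a plaque. Moreover, $b$ sweeps at the root of this plaque and $a$ sweeps at all of its sites.
\end{lemma}

\begin{proof}
A register that sweeps makes moves of both kinds. So its site is correct and all its controllers sweep. Only finitely many registers move, so following the arrows from $x$ leads to a root at which $b$ sweeps. Then $a$ sweeps at this root, and hence at all its descendants. These are therefore correct and finite in number.
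\end{proof}

Let $A_x$ and $B_x$ be the adjacency matrices of the moves of $a_x$ and $b_x$. They are Hermitian, have norm at most $2$, and are supported in $x+\{-1,0,1\}^2$. Let $n_x$ be the projection on the occupied states at $x$, and $n_x^{(k)}$ the projection on those with $b_x=k$.

For upper bounds we use one observation repeatedly. Let $h$ be a real diagonal operator plus a real combination of moves, and let $\sigma$ be a basis vector. The span of the configurations reachable from $\sigma$ by these moves is invariant under $h$. So for $t\ge0$,
\begin{equation}\label{reach}
\|e^{th}\sigma\|\le e^{t(h_1+h_2)},
\end{equation}
where $h_1$ is the largest diagonal entry on that span and $h_2$ is the norm of the off-diagonal part there. Lower bounds come from the next lemma, proved in Appendix \ref{app}.

\begin{lemma}\label{amp}
Let $0<\gamma\le1$ and $c_\gamma=37+4\log(4/\gamma)$. For each power $\ell$ of $q$ there is a plaque of side $\ell$, surrounded by vacancies, such that for $t\ge1$
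\[
\Big\langle\mathbf2\Big|\exp\Big(t\sum_x\big(n_x^{(2)}+\gamma A_x+\gamma B_x\big)\Big)\Big|\mathbf0\Big\rangle\ge e^{(t-c_\gamma)\ell^2}.
\]
Here $\mathbf0$ and $\mathbf2$ are its configurations with all registers equal to $0$ and to $2$.
\end{lemma}

\subsection{Proof of Theorem \ref{fail}(1)}\label{part1}
Take $q=2$. Let $A'_x$ be the part of $A_x$ in which $x$ is a tip, and $B'_x$ the part of $B_x$ in which $x$ is a root. Put
\begin{equation}\label{h}
h=n_0^{(2)}+\gamma\big(A_0+B_0-A'_{-e_1}-B'_{e_1}\big).
\end{equation}
The smallest rectangle containing its support is $[-1,2]\times[-1,1]$. So $h_{\La_L}$ is the sum of $\tau_jh$ over a rectangle with $\ell=L-3$ columns, which we number $1,\dots,\ell$, and $\ell+1$ rows.

The sum telescopes. Moves of $b$ at roots survive only in columns $1$ and $\ell+1$. Moves of $a$ at tips survive only in columns $0$ and $\ell$. There are no moves of $a$ in column $\ell+1$. By Lemma \ref{rigid}, a $b$-register can sweep only in a plaque with its root in column $1$ and its tip in column $\ell$. Lemma \ref{shape} leaves two cases.
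\begin{itemize}
\item If $\ell$ is not a power of $2$, no $b$-register sweeps under the moves in $h_{\La_L}$.
\item If $\ell$ is a power of $2$, the plaque of Lemma \ref{amp} fits in the rectangle, and $h_{\La_L}$ acts on it as the operator in that lemma.
\end{itemize}

Take $\gamma=1/16$ and $X=n_0^{(0)}$, and let $\Phi$ consist of the translates of $-h$. Put $t=\beta/2K\ge1$ and $T=e^{th_\La}e^{tX_\La}$. Then $NP^K_\La=\log\Tr(T^*T)^K$. In a space of dimension $\nu$,
\begin{equation}\label{col}
\max_\sigma\|T\sigma\|^{2K}\le\Tr(T^*T)^K\le\nu^{K+1}\max_\sigma\|T\sigma\|^{2K},
\end{equation}
where $\sigma$ runs over the basis.

In the first case, a site with $b=0$ in $\sigma$ never reaches $b=2$. So \eqref{reach} gives $\|T\sigma\|\le e^{t(1+8\gamma)N}$, and
\[
P^K_{\La_L}\le\tfrac32\beta+(K+1)\log D.
\]
In the second case, $\|T\mathbf0\|\ge e^{(2t-c_\gamma)\ell^2}$, and
\[
P^K_{\La_L}\ge2\beta-2Kc_\gamma-o(1).
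\]
These bounds exclude convergence if $\beta\ge C'(K+1)$ with $C'$ large. \qed

\subsection{Proof of Theorem \ref{fail}(2)}
We encode the previous model in the given spins. Let $D'$ be their dimension, and work in an eigenbasis of $-\Phi_{\{0\}}$. After adding a constant, the eigenvalues lie in $[0,\Delta]$, with $\Delta>0$ attained at a basis vector $\uparrow$ and $0$ at a basis vector $\downarrow$. Put $\mu=\Delta+\log D'$ and $\gamma=\Delta/(16\mu)$.

For large $m$, represent each occupied state by an $m\times m$ \emph{pattern}:
\begin{itemize}
\item the top row is all $\uparrow$, and every other row begins and ends with $\downarrow$;
\item the rest of the second row is $\uparrow$;
\item the rest of the third row names the state in binary;
\item all remaining sites, at least $m^2-5m$ of them, are $\uparrow$ if $b=0$ and $\downarrow$ otherwise.
\end{itemize}
By the first rule, two overlapping patterns occupy the same rows. By the second, they share only a boundary column, which is the same in all patterns. So replacing one pattern by another neither creates nor alters any other pattern.

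Call $x$ occupied, in a given state, if $x+\{0,\dots,m-1\}^2$ shows the pattern of that state, and vacant otherwise. Define $h$ by \eqref{h}, with $me_i$ in place of $e_i$ throughout, and let $X=\mu m^2h$. For $L=m(\ell+4)-1$, each coset of $m\Z^2$ carries the system of Section \ref{part1} with $\ell$ columns. Put $T=e^{X_\La/2K}e^{-H_\La/2K}$. Below, $o_m(1)\to0$ as $m\to\infty$, uniformly in large $\ell$.

If $\ell$ is a power of $2$, encode $\mathbf0$ on one coset and set all other spins to $\downarrow$. No other pattern occurs, since its top row would lie in the encoded square. Lemma \ref{amp} with $t=\mu m^2/2K$ gives
\[
P^K_{\La_L}\ge\frac{\ell^2}N\big(\mu m^2-2Kc_\gamma+\Delta(m^2-5m)\big)\ge\mu+\Delta-o_m(1).
\]

Otherwise, split the space into invariant sectors by fixing the positions of the patterns and the spins outside them. If there are $n$ patterns, they cover at least $\varphi N:=nm(m-1)$ sites, so $\varphi\le1$. There are at most $\binom Nn(D')^{(1-\varphi)N}$ such sectors, each of dimension at most $D^n$. Suppose that $n'\le n$ of the patterns in $\sigma$ have $b\ne0$. By \eqref{reach},
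\begin{align*}
2K\log\|T\sigma\|&\le\mu m^2(n'+8\gamma n)+\Delta\big(N-n'(m^2-5m)\big)\\
&\le N\big(\Delta+\varphi\log D'+8\gamma\mu+o_m(1)\big).
\end{align*}
Use \eqref{col} in each sector, and note that $\binom NnD^{n(K+1)}\le e^{No_m(1)}$. This gives
\[
P^K_{\La_L}\le\mu+\Delta/2+o_m(1).
\]
For a fixed large $m$, the two bounds exclude convergence. \qed

\subsection{Proof of Theorem \ref{kms}}
We return to the unencoded model. Take $q=53$ and $\gamma=1/600$, and let the interaction consist of the terms $-h_x$, where
\[
h_x=n_x^{(2)}-(1+73\gamma)n_x+\gamma(A_x+B_x).
\]
Let $X$ be diagonal, equal to $1$ on the states with colour $+$ and $b=0$, to $-1$ on the states with colour $-$, and to $0$ otherwise. Let $\omega$ be a $\beta$-KMS state; at least one exists \cite{BR}. Put $z=De^{-\beta\gamma}$, which is small for large $\beta$. Two sites are adjacent if their $\ell^\infty$-distance is $1$. We write $\partial S$ for the outer boundary of $S$, and $v_S=\prod_{x\in S}(1-n_x)$.

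\smallskip\noindent\textbf{Occupied sites are rare.}
The Roepstorff--Araki--Sewell inequality \cite[Theorem 5.3.15]{BR} says that, for local $O$,
\[
\beta\,\omega(O^*[H,O])\ge\omega(O^*O)\log\frac{\omega(O^*O)}{\omega(OO^*)},
\]
where $H=-\sum_yh_y$. Let $E$ be a projection fixing the occupation of finitely many sites other than $x$. It commutes with every $h_y$. Take $O_\sigma=E\,|\text{vacant}\rangle\langle\sigma|_x$, where $\sigma$ runs over the occupied states. Then
\[
\sum_\sigma O_\sigma^*[H,O_\sigma]\le(-73\gamma+2\cdot9\cdot4\gamma)\,En_x=-\gamma En_x.
\]
Here the first term comes from the diagonal part of $h_x$. The second comes from the off-diagonal parts of the nine $h_y$ that may act on $x$. Sum the inequality over $\sigma$ and use the log-sum inequality, with $\omega(O_\sigma O_\sigma^*)\le\omega(E)$. The result is
\begin{equation}\label{rare}
\omega(En_x)\le z\,\omega(E).
\end{equation}
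So $k$ given sites are all occupied with probability at most $z^k$, and all vacant with probability at least $2^{-k}$.

\smallskip\noindent\textbf{Uniqueness.}
For finite $S$, let $h_S\in\cB_S$ be $\sum_{x\in S}h_x$, evaluated with $\partial S$ vacant. The projection $v_{\partial S}$ is conserved and annihilates $h_y$ for $y\in\partial S$. So the matrix algebra $v_{\partial S}\cB_S$ is invariant under the dynamics, which is generated there by $-h_S$. The KMS state of a matrix algebra is its Gibbs state, and $h_S$ annihilates the vacant configuration. Hence
\begin{equation}\label{dlr}
\omega(v_{\partial S}O)=\omega(v_{S\cup\partial S})\Tr(e^{\beta h_S}O),\qquad O\in\cB_S.
\end{equation}

We now argue as in disagreement percolation \cite{vdB}. Let $\omega'$ be another KMS state and $O\in\cB_\La$. In $\omega\otimes\omega'$, consider the sites occupied in at least one copy. By \eqref{rare}, their clusters are almost surely finite. Let $S$ be the union of $\La$ and the clusters meeting $\La\cup\partial\La$. The event that $S$ equals a given set is the product of $v_{\partial S}\otimes v_{\partial S}$ and an exchange-symmetric projection in $\cB_S\otimes\cB_S$. By \eqref{dlr}, its product with $O\otimes1-1\otimes O$ has expectation zero. Summing over $S$ gives $\omega(O)=\omega'(O)$. So $\omega$ is unique, and hence translation invariant.

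\smallskip\noindent\textbf{Favourable volumes.}
Let $\ell=q^k$ and $L=(\ell-1)/2$. Place the plaque $S$ of Lemma \ref{amp} so that $\La_L$ is its south-east corner square. All sites of $\La_L$ then have colour $+$, so $X_{\La_L}=L^2$ in the configuration $\mathbf0$. By Lemma \ref{amp},
\[
\langle\mathbf0|e^{\beta h_S}|\mathbf0\rangle\ge\langle\mathbf2|e^{\beta h_S/2}|\mathbf0\rangle^2\ge e^{-(73\gamma\beta+2c_\gamma)\ell^2}.
\]
Use \eqref{dlr}, the bound $\omega(v_{S\cup\partial S})\ge2^{-(\ell+2)^2}$, and $4\cdot73\gamma<1/2$. We find
\begin{equation}\label{good}
L^{-2}\log\omega(e^{\beta X_{\La_L}})\ge\beta/2-8c_\gamma-4\log2-o(1).
\end{equation}

\smallskip\noindent\textbf{Unfavourable volumes.}
Let $L=16q^k$ and $\La=\La_L$. Decompose according to the union $S$ of the occupied clusters that meet $\La$, and the configuration $\sigma$ on $S$. By \eqref{dlr},
\begin{equation}\label{sum}
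\omega(e^{\beta X_\La})\le\sum_S\sum_\sigma\langle\sigma|e^{\beta h_S}|\sigma\rangle\,e^{\beta X_{S\cap\La}(\sigma)}.
\end{equation}
Let $n$ be the number of sites of $S$ that have $b=0$ and lie in no plaque. By Lemma \ref{rigid} they never reach $b=2$. So \eqref{reach} gives
\[
\langle\sigma|e^{\beta h_S}|\sigma\rangle\le e^{-\beta(n+69\gamma|S|)}.
\]
There are four kinds of contribution to $X_{S\cap\La}(\sigma)$.
\begin{itemize}
\item Sites outside the plaques contribute at most $n$.
\item A plaque inside $\La$ contributes at most $0$, since its colours are balanced.
\item Plaques of side at most $q^k$ that cross the boundary of $\La$ cover at most $4q^kL=L^2/4$ sites of $\La$.
\item Larger plaques contribute at most $L^2$ in total. If there is one, then $|S|\ge q^{2k+2}$ by Lemma \ref{shape}, so $L^2\le(16/q)^2|S|\le68\gamma|S|$.
\end{itemize}
Each term of \eqref{sum} is therefore at most $e^{\beta L^2/4-\beta\gamma|S|}$. There are at most $D^{|S|}$ configurations $\sigma$. Every component of $S$ meets $\La$, so for small $z$,
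\[
\sum_Sz^{|S|}\le\Big(1+\sum_{S'\ni0\ \text{connected}}z^{|S'|}\Big)^{L^2}\le2^{L^2}.
\]
Thus $L^{-2}\log\omega(e^{\beta X_{\La_L}})\le\beta/4+\log2$. Together with \eqref{good}, this proves the theorem for large $\beta$. \qed

\appendix
\section{Proof of Lemma \ref{amp}}\label{app}

We follow the counting method of \cite{B}, with a tree adapted to our arrows. Let $n=\ell^2$. Let $\nu(i)$ be the exponent of $2$ in $i$, with $\nu(0)=\infty$. At $(i,j)\ne(0,0)$, let the arrow point west if $\nu(i)\le\nu(j)$, and south otherwise. Let $k_x$ be the number of descendants of $x$, including $x$.

The quantity $\bar\nu=\max(\nu(i),\nu(j))$ does not decrease along arrows. So if $i,j\ge1$, a path of arrows ending at $x=(i,j)$ never meets a row or column whose index is divisible by $2^{\bar\nu(x)+1}$. Hence $k_x\le4^{1+\nu(i)+\nu(j)}$. We have $\sum_{0<i<\ell}\nu(i)\le\ell$, and $k_x\le n$ on the axes. Therefore
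\[
\sum_x\log k_x\le3n\log4+2\ell\log n\le9n.
\]
The number of orderings of a rooted tree in which parents precede their children is $n!/\prod_xk_x$, see \cite[Lemma 6.2]{B}. Here it is at least $n!\,e^{-9n}$.

One can pass from $\mathbf0$ to $\mathbf2$ in four rounds of $n$ moves:
\begin{enumerate}
\item all $b$ go from $0$ to $1$, children before parents;
\item all $a$ go from $0$ to $1$, parents before children;
\item all $a$ go from $1$ to $2$, children before parents;
\item all $b$ go from $1$ to $2$, parents before children.
\end{enumerate}
The operator $h=\sum_x(n_x^{(2)}+\gamma A_x+\gamma B_x)$ has nonnegative entries. Keeping only these sequences in the term of order $4n$ of the exponential series, we get
\[
\langle\mathbf2|e^h|\mathbf0\rangle\ge\gamma^{4n}\frac{(n!)^4}{(4n)!}e^{-36n}\ge(\gamma/4)^{4n}e^{-36n}.
\]
Finally, $\langle\mathbf2|e^{th}|\mathbf0\rangle\ge\langle\mathbf2|e^{(t-1)h}|\mathbf2\rangle\langle\mathbf2|e^h|\mathbf0\rangle$, and the first factor is at least $e^{(t-1)n}$. \qed

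\end{document}
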